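\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{conv}[thm]{Convention}

\def\co{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\tmf}{{\rm tmf}}
\newcommand{\BPP}[1]{{\rm BP}{\left\langle#1\right\rangle}}
\newcommand{\Ei}{{\mathcal E}_\infty}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\CP}{\mb{CP}^\infty}

\title{Strictly commutative realizations of the tower of truncated
Brown-Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

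\begin{document}
\maketitle

\begin{abstract}
Lawson and Naumann realized the map $\BPP{2}\to\BPP{1}$ at the prime $2$
by a map of $\Ei$-ring spectra. We determine all primes and heights at
which such a realization exists. A generalized $\BPP{n}$ with an
$\Ei$-structure exists at the prime $p$ if and only if $n\le 2$ or
$(n,p)=(3,2)$, and in these cases the whole tower
$\BPP{n}\to\cdots\to\BPP{0}$ is realized by $\Ei$-maps. The example of
height $3$ comes from the Picard modular surface of $\mb Q(\sqrt{-7})$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The program of Ausoni and Rognes \cite{ausoni-rognes} studies algebraic
$K$-theory along the tower of truncated Brown-Peterson spectra
$\BPP{n}$. Hahn and Wilson \cite{hahn-wilson} constructed
${\mathcal E}_3$-forms of all of these spectra and proved redshift for
them. Trace methods have more tools available when the rings, and the
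maps between them, are strictly commutative. It is therefore natural to
ask how much of the tower exists among $\Ei$-ring spectra.

Write $\cA^*$ for the mod-$p$ Steenrod algebra and $E(n)$ for the
subalgebra generated by the Milnor primitives $Q^0,\ldots,Q^n$. A
\emph{generalized $\BPP{n}$} is a complex oriented $p$-local ring
spectrum $R$ for which $\mb Z_{(p)}[v_1,\ldots,v_n]\to\pi_*R$ is an
isomorphism. Its cohomology is $\cA^*/\!/E(n)$ \cite[Theorem 4.4]{LN2}.
Our starting point is the following theorem.

\begin{thm}[Lawson-Naumann {\cite[Theorem 1.2]{LN2}}]\label{thm:LN}
At $p=2$ there is a commutative square of $\Ei$-ring spectra
\[
\xymatrix{\tmf_{(2)}\ar[r]\ar[d] & ko_{(2)}\ar[d]\\
\tmf_1(3)_{(2)}\ar[r] & ku_{(2)}.}
\]
Its lower row is the quotient of a generalized $\BPP{2}$ by $v_2$, and
realizes the projection $\cA^*/\!/E(1)\to\cA^*/\!/E(2)$. Its upper row
realizes $\cA^*/\!/\cA(1)\to\cA^*/\!/\cA(2)$.
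\end{thm}

Hill and Lawson later constructed such maps for general level
structures \cite{HL-level}. The upper row cannot be continued to
$\cA^*/\!/\cA(3)$, by the solution of the Hopf invariant one problem.
For the lower row the picture has been incomplete. An $\Ei$-form of
$\BPP{2}$ exists at $p=3$ \cite{HL-shimura}. Lawson and Naumann
\cite{LN1} reduced existence at other primes to a condition on power
operations, which they left open. An unpublished manuscript of
Devalapurkar \cite{devalapurkar}, not used here, announces an $\Ei$-form
of the periodic Johnson-Wilson theory of height $2$ at every prime. In
the other direction, Lawson \cite{lawson} for $p=2$ and Senger
\cite{senger} for odd $p$ showed that $\BPP{n}^\wedge_p$ has no
$\Ei$-structure when $n\ge4$. Senger \cite[Section 1.3]{senger} asked
about the remaining cases: $\BPP{2}$ for $p\ge5$, and $\BPP{3}$ at any
prime. We answer both questions, and realize the maps as well as the
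objects.

\begin{thm}\label{thm:main}
For a prime $p$ and an integer $n\ge0$, the following are equivalent.
\begin{enumerate}[i)]
\item Either $n\le2$, or $n=3$ and $p=2$.
\item Some connective $p$-local $\Ei$-ring spectrum of finite type has
mod-$p$ cohomology $\cA^*/\!/E(n)$.
\item There are maps of $\Ei$-ring spectra
\[
R_n\to R_{n-1}\to\cdots\to R_0=H\mb Z_{(p)},
\]
with $R_i$ a generalized $\BPP{i}$, which induce the projections
\[
\cA^*/\!/E(n)\leftarrow\cA^*/\!/E(n-1)\leftarrow\cdots\leftarrow
\cA^*/\!/E(0).
\]
Moreover $\pi_*R_i=\mb Z_{(p)}[x_1,\ldots,x_i]$ for compatible classes
$x_j\equiv v_j$ mod $(p,\ldots,v_{j-1})$, and there are cofiber
sequences of $R_i$-modules
\[
\Sigma^{2(p^i-1)}R_i\stackrel{\cdot x_i}{\longrightarrow}R_i
\longrightarrow R_{i-1}.
\]
\end{enumerate}
When $n=2$, at every prime, one can take $R_1$ to be the Adams summand
$\ell$, and orient $R_2$ so that $R_2\to\ell$ sends the Hazewinkel
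generator $v_1$ to $v_1$ and $v_2$ to zero.
\end{thm}

In the tower of height $3$ we do not identify $R_2$ and $R_1$ with
$\tmf_1(3)_{(2)}$ and $ku_{(2)}$. As in Theorem~\ref{thm:LN}, the classes
$v_j$ with $j>i$ are not required to vanish in $R_i$.

The three new cases need different arguments. At height $2$ we satisfy
the condition of \cite{LN1} by successive approximation of a coordinate
on Lubin-Tate space. At height $3$ and odd $p$, the $K(2)$-local power
operations lead to a functional equation with no solution. At height $3$
and $p=2$ we follow the idea of \cite{taf,HL-shimura} and use a Shimura
variety. We show that a ring of Picard modular forms for
$\mb Q(\sqrt{-7})$ is polynomial over $\mb Z_2$ on generators of weights
$1$, $3$ and $7$. (The arithmetic group involved was studied by Deraux
\cite{deraux}; for other free algebras of forms on balls, see
\cite{wang-williams}.) The moduli stack has automorphisms of order $2$,
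which contribute unwanted cohomology. We remove them $K(2)$-locally by
replacing $BO(2)$ with $BSU(2)$.

Section~\ref{sec:surface} computes the ring of modular forms.
Section~\ref{sec:maps} builds the spectra and maps by chromatic
fracture, following the pattern of \cite{LN1,LN2}.
Section~\ref{sec:power} contains the two arguments with power
operations, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.

\begin{conv}
Orientations are $p$-typical and the $v_i$ are the Hazewinkel
generators. Graded rings are completed degreewise. A \emph{complete
$\BPP{n}$} is a complex oriented $\Ei$-ring spectrum with homotopy ring
$\mb Z_p[v_1,\ldots,v_n]$. Maps between $\Ei$-ring spectra are
$\Ei$-maps.
\end{conv}

\section{A Picard modular surface at the prime $2$}\label{sec:surface}

Let $O_7$ be the ring of integers of $\mb Q(\sqrt{-7})$. The prime $2$
splits, and we fix an embedding $O_7\to\mb Z_2$. Let $L=O_7^3$, with the
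Hermitian form $h={\rm diag}(1,1,-1)$. The similitude group of the
quadratic space $L/\sqrt{-7}L$ is $O_3(\mb F_7)\times\mu_3(\mb F_7)$.
Let $\chi$ be the spinor norm on the first factor. It sends the
reflection in $e$ to the Legendre symbol of $h(e,e)$. Thus $\chi$ is
trivial on reflections in vectors of norm $1$, while $\chi(-1)=-1$.

Let $X$ be the PEL moduli stack over $\mb Z_2$ attached to $L$ and the
level subgroup $\ker\chi\subset GU(L\otimes\widehat{\mb Z})$. It is an
\'etale double cover of the moduli of principally polarized abelian
threefolds $A$ with an $O_7$-action of signature $(2,1)$. The
automorphisms of a geometric point of $X$ are those automorphisms of the
polarized $O_7$-module $A$ on which $\chi$ is trivial. In particular
$-1$ is never one of them. Write $\mb F=\overline{\mb F}_2$ and
$W=W(\mb F)$. We use three standard facts.

\begin{enumerate}[i)]
\item $X$ is a smooth separated Deligne-Mumford stack of relative
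dimension $2$. We have $A[2^\infty]=\mb G\oplus\mb G^\vee$ with $\mb G$
of height $3$ and dimension $1$, and deforming a point of $X$ is the same
as deforming $\mb G$ \cite[Chapters 6 and 7]{taf}.
\item Since $O_7$ has class number one, $X(\mb C)$ is the orbifold
quotient of the complex $2$-ball by $U(L)\cap\ker\chi\cong PU(L)$. By the
volume formula \cite{holzapfel,prasad}, its Euler characteristic is
\[
\tfrac34\,\zeta(-1)\,L(-2,\chi_{-7})
=\tfrac34\cdot\tfrac1{12}\cdot\tfrac{16}7=\tfrac17.
\]
\item The coarse space of $X_W$ is open and dense in a normal scheme $S$,
flat and projective over $W$, with complement finite over $W$. A power of
the determinant $\mathcal L$ of the Hodge bundle of $A$ descends and
extends to an ample line bundle on $S$ \cite[Theorem 7.2.4.1]{lan}.
\end{enumerate}

Let $\omega$ be the line bundle of invariant differentials of $\mb G$,
and put
\[
M=\bigoplus_{m\ge0}H^0(X,\omega^m).
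\]
The \emph{height} of a point of characteristic $2$ is that of the formal
part of $\mb G$. The Hasse invariant $v_1$ is a section of $\omega$ on
$X_{\mb F_2}$; let $Z$ be its zero locus. By i), $Z$ is a smooth curve,
and $v_2\in H^0(Z,\omega^3)$ has simple zeros at the points of height
$3$. Let $\pi\co X_W\to S$ be the projection, $S_0$ the special fiber of
$S$, and $C=\pi(Z_{\mb F})$.

\begin{lem}\label{lem:degree}
The stack $Z$ is proper, its canonical bundle is $\omega^4$, and
$\deg(\omega|_Z)=1/21$. The preimage of $C$ in the normalization
$\tilde S$ of $(S_0)_{\rm red}$ is the support of an ample divisor. In
particular, a closed subset of $S_0$ that misses $C$ is finite.
\end{lem}

\begin{proof}
If $A$ has bad semistable reduction, then $O_7$ acts on the toric part,
which therefore contributes a multiplicative subgroup to $\mb G$. So
points of $Z$ have potentially good reduction, and $Z$ is proper.

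The Dieudonn\'e bundle of $\mb G$ has determinant
$\omega\otimes(\det\omega_{\mb G^\vee})^{-1}$. On $X_{\mb F_2}$, the Hodge
and conjugate filtrations identify this line bundle with its Frobenius
pullback, which is its square. Hence it is trivial. Together with the
Kodaira-Spencer isomorphism
$\Omega^1\cong\omega\otimes\omega_{\mb G^\vee}$, this gives
$\mathcal L\cong\omega^2$ and $\Omega^2\cong\omega^3$ on $X_{\mb F_2}$.
Adjunction gives $\Omega^1_Z\cong\omega^4$.

A power of $v_1$ now defines a section of an ample bundle on $\tilde S$;
it extends over the finite boundary by normality. Its zero locus has no
isolated points, so it is the preimage of the closed set $C$.

To find the degree, we compute on a finite \'etale cover of neat level
and divide by the degree of the cover. Over $\mb C$, the log canonical
class is numerically $\frac32\mathcal L$, and by proportionality
\cite{mumford-prop} its square is three times the Euler characteristic.
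Thus $\mathcal L^2=\frac49\cdot\frac37=\frac4{21}$. By flatness the same
holds on the special fiber, where $\mathcal L^2=4\deg(\omega|_Z)$.
\end{proof}

Call a point of $X$ of characteristic zero \emph{split} if $A$ is a
product $A_2\times A_1$ of polarized $O_7$-modules, where $A_1$ is an
elliptic curve whose contribution to $\mb G$ has dimension zero. Over
$\mb C$, these are the points on the mirrors of reflections in vectors of
norm $1$. They form a nonempty closed curve, defined over $\mb Q_2$. Let
$H$ be its closure in $S$. By the choice of $\chi$, a split point has the
automorphism $\sigma=(1,-1)$.

\begin{prop}\label{prop:curve}
The coarse space of $Z_{\mb F}$ is $\mb P^1$, and exactly two of its
points have nontrivial automorphisms.
\begin{enumerate}[i)]
\item The unique point $\xi_3$ of height $3$ has group $C_7$.
\item One point $\xi_2$ of height $2$ has group
$C_3\times\langle\sigma\rangle$. Here $C_3$ acts on the formal part of
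$\mb G$ alone, and $\sigma$ acts by $1$ on the formal part and by $-1$ on
the \'etale part.
\end{enumerate}
We have $H\cap C=\{\xi_2\}$. Moreover
$H^0(Z,\omega^*)=\mb F_2[v_2,\bar x_3]$, where $\bar x_3$ has weight $7$
and vanishes only at $\xi_2$, and $H^1(\mb P^1,\pi_*\omega^m)=0$ for
$m\ge0$.
\end{prop}

\begin{proof}
Automorphism groups act faithfully on $\mb G$. The only involution in a
division algebra is $-1$. So the group at a point of height $3$ has odd
order, and embeds in $\mb F_8^\times$ through its action on $\omega$. The
sum of $1/|{\rm Aut}|$ over these points is $\deg\omega^3=1/7$, which
proves i). By ampleness $v_2$ vanishes somewhere on each component of
$Z_{\mb F}$, so $Z_{\mb F}$ is connected. Its generic stabilizer is
trivial, because $C_7$ acts faithfully on the tangent line at $\xi_3$.

The special fiber of $H$ is a projective curve, so it meets $C$. A point
of $H\cap C$ is the reduction of a split point. It therefore has height
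$2$ and an automorphism $\sigma$ as in ii). Let $\xi_2$ be such a point.

Let $g$ be the genus of the coarse curve. The Hurwitz formula reads
\[
\tfrac4{21}=2g-2+\tfrac67+\sum_{\xi\ne\xi_3}\delta_\xi,
\qquad\text{that is,}\qquad
\sum_{\xi\neq\xi_3}\delta_\xi=\tfrac43-2g.
\]
Here $\delta_\xi$ is the exponent of the different divided by
$|{\rm Aut}(\xi)|$. It is at least $\frac12$ if the group is nontrivial,
and at least $1$ if the group has even order. Hence $g=0$, no further
point has automorphisms, and $\delta_{\xi_2}=\frac43$. In particular $3$
divides $|{\rm Aut}(\xi_2)|$. This group is the product of
$\langle\sigma\rangle$ with a group of automorphisms of the formal part.
The latter does not contain $-1$, so it embeds in $\mb F_4^\times$. This
proves ii).

A rational section of $\omega$ gives a $\mb Q$-divisor $\Delta$ on
$\mb P^1$ with $\pi_*\omega^m=\cO(\lfloor m\Delta\rfloor)$. It has degree
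$1/21$, and its only denominators divide $6$ at $\xi_2$ and $7$ at
$\xi_3$. Thus $\Delta\sim\frac13\xi_2-\frac27\xi_3$. This is the divisor
of $\cO(1)$ on the weighted projective line $\mb P(3,7)$, and the
remaining claims follow.
\end{proof}

Let $G$ be the formal part of $\mb G$ at $\xi_2$. A deformation of
$G\oplus\mb Q_2/\mb Z_2$ consists of a deformation of $G$ and a point $s$
on it, which gives the extension class \cite[Section 4]{drinfeld}. The
deformation ring is thus $W[[u_1,s]]$. The involution $\sigma$ fixes
$u_1$ and a generator of $\omega$, and sends $s$ to $[-1](s)$. Put
$y=s\cdot[-1](s)$. The deformation ring is free over $W[[u_1,y]]$ on $1$
and $s$, and $[-1](s)\ne s$ even modulo $(2,u_1)$. Hence
\begin{equation}\label{eq:invariants}
W[[u_1,s]]^\sigma=W[[u_1,y]],\quad
\mb F[[u_1,s]]^\sigma=\mb F[[u_1,y]],\quad
\mb F[[s]]^\sigma=\mb F[[y]].
\end{equation}
The section $\bar x_3$ is a unit times $y$ in the last ring. The groups
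$C_3$ and $C_7$ have odd order. It follows that, along $C$, the formation
of $\pi_*\omega^m$ commutes with reduction modulo $2$ and modulo
$(2,v_1)$.

\begin{thm}\label{thm:forms}
We have $M=\mb Z_2[x_1,x_2,x_3]$, where $x_1,x_2,x_3$ have weights
$1,3,7$ and lift $v_1,v_2,\bar x_3$. One can choose $x_3$ to vanish on the
locus $s=0$ in the deformation space of $\xi_2$.
\end{thm}

\begin{proof}
Each component of $S_0$ contains $C$, and along $C$ the scheme $S_0$ is
normal by the remark above. So $S_0$ is irreducible. It has no embedded
points, since $S$ is normal, and is therefore integral. By
Lemma~\ref{lem:degree}, $\tilde S\to S_0$ is an isomorphism outside a
finite set disjoint from $C$.

\emph{The surface $\tilde S$.} Along $C$ it has two isolated cyclic
quotient singularities, of orders $3$ and $7$. Orbifold adjunction gives
\[
(K_{\tilde S}+C)\cdot C=-2+\tfrac23+\tfrac67<0.
\]
As $C$ is ample, no positive multiple of $K_{\tilde S}$ is effective. All
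plurigenera of a resolution therefore vanish, and the resolution is
birationally ruled \cite{mumford-class}. The preimage of $C$ is a
connected union of rational curves. If the base of the ruling had
positive genus, a general fiber would miss this preimage, contradicting
ampleness. So the resolution is rational, and $H^1(\tilde S,\cO)=0$.

Multiplication by $v_1$ gives exact sequences on $\tilde S$
\[
0\to\cO((m-1)C)\to\cO(mC)\to\pi_*(\omega^m|_{Z_{\mb F}})\to0.
\]
By Proposition~\ref{prop:curve} and induction, $H^1(\cO(mC))=0$ for
$m\ge0$, and $\bigoplus_m H^0(\cO(mC))$ is polynomial on $v_1$ and lifts
of $v_2$ and $\bar x_3$. Hence $\tilde S\cong\mb P(1,3,7)$.

\emph{The surface $S_0$ is normal.} Consider the image of a general line
under the separable map $\mb P^2\to\mb P(1,3,7)$ of degree $21$. This is
a map $f\co\mb P^1\to S_0$ into the smooth locus of $S/W$. The pullback
of the tangent bundle is ample, since it receives a generically
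surjective map from $\cO(1)\oplus\cO(2)$. So $f$ lifts to $W$, and the
generic fiber $S_\eta$ has a very free rational curve in its smooth
locus. A resolution of $S_\eta$ then has no nonzero $1$-forms, and
$H^1(S_\eta,\cO)=0$. By flatness,
\[
1\le\chi(\cO_{S_\eta})=\chi(\cO_{S_0})
=1-{\rm length}(\cO_{\tilde S}/\cO_{S_0}).
\]
Thus $S_0=\tilde S$.

\emph{Lifting the sections.} Let $\mathcal F_m$ be the reflexive
extension of $\pi_*\omega^m$ to $S$, so that
$H^0(\mathcal F_m)=M_m\otimes W$. Along $S_0\setminus C\cong\mb A^2$ the
scheme $S$ is regular, so $\mathcal F_m$ is invertible there. Near $C$ we
know that $\mathcal F_m/2\cong\cO(mC)$. These two sheaves on $S_0$ are
therefore reflexive and agree outside a finite set, so they are
isomorphic. Since $H^1(\cO(mC))=0$, all sections lift to $S$. After
descent from $W$ to $\mb Z_2$ we obtain $M=\mb Z_2[x_1,x_2,x_3]$. The
resulting map $S\to\Proj(M\otimes W)$ is an isomorphism, because it is
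one on special fibers.

\emph{The choice of $x_3$.} The divisor $H$ is cut out by a squarefree
homogeneous element $f\in M$ prime to $2$. Since $H\cap C=\{\xi_2\}$, we
have $f\equiv x_3^j$ mod $(2,x_1)$ for some $j\geq 1$. The ring
$W[[u_1,y]]$ is the completion of $(M\otimes W)/(x_2-1)$ at
$(2,x_1,x_3)$, so $f$ remains squarefree in it. At a split point the
connected-\'etale sequence of $\mb G$ splits, so $s=0$. Hence $f$ is a
unit times $y$. This forces $j=1$, and we replace $x_3$ by $f$.
\end{proof}

\section{Constructing the spectra and the maps}\label{sec:maps}

\subsection{The $K(2)\vee K(3)$-local spectrum}\label{subsec:k2}

In this subsection $p=2$. The point $\xi_2$ is Galois invariant, and
gerbes over finite fields are neutral, so $\xi_2$ is defined over
$\mb F_2$. We twist $\mb G$, over all of $X$, by an unramified
$\mb Z_2^\times$-valued character so that its fiber at $\xi_2$ is
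$G\oplus\mb Q_2/\mb Z_2$ over $\mb F_2$. This tensors $\omega$ with a free
$\mb Z_2$-module of rank one and does not affect
Theorem~\ref{thm:forms}. Put
\[
Z_1=Z\setminus\{\xi_2\},\qquad
Z_2=[\Spec\mb F_4[[s]]/(S_3\times C_2)],\qquad
Z_{12}=Z_1\times_ZZ_2.
\]
Here $Z_2$ is the completion of $Z$ at $\xi_2$. The group
$S_3=C_3\rtimes{\rm Gal}(\mb F_4/\mb F_2)$ acts through $(\mb F_4,G)$, and
$C_2=\langle\sigma\rangle$. The stack $Z_{12}$ is the spectrum of a local
field $k$ of characteristic $2$.

We use the following theorem of Lurie
\cite[Theorems 3.0.11 and 6.0.3]{lurie}. Let $A_0$ be an $F$-finite
Noetherian $\mb F_2$-algebra with a nonstationary one-dimensional
$2$-divisible group. There is an $\Ei$-ring spectrum $\cD(A_0)$,
functorial in these data, which carries the universal oriented
deformation. It is even, its $\pi_0$ is the classical deformation ring,
and its $\pi_{2m}$ is $\omega^m$.

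This applies whenever $\Spec A_0$ is \'etale over $Z$ or $Z_2$. In that
case the deformation ring is the completion of $X$ along $\Spec A_0$. So
there is a natural map $M\to\pi_{2*}\cD(A_0)$, and $(2,x_1)$ is a regular
sequence with quotient $H^0(\Spec A_0,\omega^*)$. The functor $\cD$
satisfies \'etale descent because its homotopy groups do, and so it
extends to stacks. Let
\[
T_1=\cD(Z_1),\qquad T_{12}=\cD(Z_{12}).
\]
Neither stack has higher quasicoherent cohomology, so the same
description of the homotopy groups holds for $T_1$ and $T_{12}$. It fails
for $\cD(Z_2)$, which we now identify and replace.

Let $E$ be the Lubin-Tate spectrum of $(\mb F_4,G)$, and $E'=E^{hS_3}$.
Then $\pi_*E'=\mb Z_2[v_1,v_2^{\pm1}]^\wedge_{(2,v_1)}$.

\begin{lem}\label{lem:BO2}
There is an $S_3\times C_2$-equivariant equivalence
$\cD(\mb F_4[[s]])\simeq E^{\CP}$, where $S_3$ acts on $E$ and $C_2$ acts
on $\CP$ by conjugation. Restriction to the base point corresponds to
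$s=0$. In particular $\cD(Z_2)\simeq(E')^{BO(2)}$.
\end{lem}

\begin{proof}
The map from $\cD(\mb F_4[[s]])$ to the oriented deformation ring of
$(\mb F_4,G\oplus\mb Q_2/\mb Z_2)$ is an isomorphism on homotopy. So it is
enough to give an equivariant oriented deformation of
$G\oplus\mb Q_2/\mb Z_2$ over $E^{\CP}$ that is universal on $\pi_0$.

Let $\widehat G$ be the Quillen formal group of $E$. By its definition
\cite[Section 4.1]{lurie}, the formal spectrum of $E^{K(N,2)}$ is
$N\otimes\widehat G$, naturally in the lattice $N$. Over
$E^{\CP}=E^{K(\mb Z,2)}$ there is thus a tautological homomorphism
$\mb Z\to\widehat G$. It is equivariant for $S_3$ and for
$C_2={\rm Aut}(\mb Z)$. Take its cofiber, in fppf sheaves of
$\mb Z$-module spectra on the formal spectrum of $\tau_{\ge0}E^{\CP}$, and
form the colimit over $j$ of the fibers of $2^j$ on this cofiber. The
result is an extension
\[
\widehat G[2^\infty]\to\mb H\to\mb Q_2/\mb Z_2,
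\]
hence a $2$-divisible group. Its identity component is the Quillen formal
group, so it is canonically oriented. On $\pi_0$ this is the classical
construction of an extension from a point (compare
\cite[Section 8.7]{katz-mazur}), applied to the universal point of the
universal deformation of $G$. So it is the universal deformation.
\end{proof}

\begin{lem}\label{lem:BSU2}
Let $T_2=(E')^{BSU(2)}$. There is a map $T_2\to T_{12}$ which, on
homotopy, is the inclusion of $\pi_*T_2=(\pi_*E^{\CP})^{S_3\times C_2}$
induced by inverting $s$ and completing.
\end{lem}

\begin{proof}
The description of $\pi_*T_2$ follows from (\ref{eq:invariants}), since
$c_2$ restricts to $s\cdot[-1](s)$ on the maximal torus. Killing the first
Chern class of the determinant shows that
\[
T_2\simeq(E')^{BU(2)}\wedge_{(E')^{BU(1)}}E'.
\]
Complexification gives maps $(E')^{BU(2)}\to(E')^{BO(2)}\to T_{12}$. We
claim that the restriction to $(E')^{BU(1)}$ factors, as a map of
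$E'$-algebras, through the augmentation to $E'$. This will give the
required map, with $c_2$ sent to $s\cdot[-1](s)$.

The determinant of $O(2)$ takes values in $C_2$. Let $k_1/k$ be the
quadratic extension given by the double cover
$[\Spec\mb F_4[[s]]/S_3]$ of $Z_2$. The restriction in question is
\begin{equation}\label{eq:det}
(E')^{BU(1)}\to(E')^{BC_2}\to\cD(k_1)^{hC_2}\simeq T_{12},
\end{equation}
where the second map comes from the unit $E'\to\cD(k_1)$. By
Artin-Schreier-Witt theory, $k_1$ is the first layer of a
$\mb Z_2$-extension $k_\infty=\bigcup k_j$. Let
$T_\infty=L_{K(2)}\operatorname{colim}\cD(k_j)$, with $\mb Z$ acting
through a topological generator $\gamma$. The map $\gamma-1$ is
surjective on $k_\infty$ with kernel $k$, by additive Hilbert 90. Reducing
modulo $(2,v_1)$ therefore shows that $T_{12}\to T_\infty^{h\mb Z}$ is an
equivalence. It follows that the second map in (\ref{eq:det}) factors
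through $(E')^{B\mb Z}$. The composite $B\mb Z\to BC_2\to BU(1)$ is null,
which proves the claim.
\end{proof}

Define $T=T_1\times_{T_{12}}T_2$. Restriction to the base point of
$BSU(2)$ gives a map $\rho\co T\to E'$.

\begin{prop}\label{prop:T}
The even homotopy of $T$ is $M$. The odd homotopy $N$ is torsion-free,
$x_1$ acts injectively on $N/2$, and $N/(2,x_1)$ vanishes above degree
$-21$. The spectrum $T$ is complex orientable, $M=\mb Z_2[v_1,v_2,v_3]$
for any orientation, and $\rho(x_3)=0$.
\end{prop}

\begin{proof}
The even and odd homotopy of $T$ are $H^0$ and $\Sigma^{-1}H^1$ of the
complex
\[
\mathcal C=(\pi_*T_1\times\pi_*T_2\to\pi_*T_{12}).
\]
Its terms are complete for the regular sequence $(2,x_1)$, and $M$ maps to
$H^0(\mathcal C)$. By Proposition~\ref{prop:curve} and
(\ref{eq:invariants}), the complex $\mathcal C/(2,x_1)$ is
\[
\mb F_2[x_2,x_3^{\pm1}]\times\mb F_2[x_2^{\pm1}][[x_3]]\to
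\mb F_2[x_2^{\pm1}]((x_3)).
\]
Its kernel is $\mb F_2[x_2,x_3]$. Its cokernel is
$\mb F_2[x_2,x_3]/(x_2^\infty,x_3^\infty)$, which has top degree $-20$.

Since $M$ surjects onto this kernel, the long exact sequence for $x_1$
shows that $x_1$ is injective on $H^1(\mathcal C/2)$, with quotient the
cokernel above. By completeness it also shows that
$H^0(\mathcal C/2)=M/2$. The same argument for multiplication by $2$ now
gives $H^0(\mathcal C)=M$, and shows that $H^1(\mathcal C)$ is
torsion-free with reduction $H^1(\mathcal C/2)$.

Differentials in the Atiyah-Hirzebruch spectral sequence for
$T^*(\mb{CP}^m)$ have torsion image, so they vanish. Hence $T$ is complex
orientable. Comparison with $T_1$ shows that $v_1\equiv x_1$ mod $2$, that
$v_2\equiv x_2$ mod $(2,x_1)$, and that $v_3$ does not vanish at $\xi_3$.
So the $v_i$ generate $M$. Finally, $\rho(x_3)=0$ by
Theorem~\ref{thm:forms} and Lemma~\ref{lem:BO2}.
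\end{proof}

\subsection{The $K(1)$-local spectra and maps}\label{subsec:k1}

Let $p$ be any prime, and let $\Pi$ be the pro-$p$ group
$\mb Z_p^\times/\mu_{p-1}$. Call a $K(1)$-local $\Ei$-ring spectrum $Y$
\emph{sparse} if $\pi_*Y$ is torsion-free and concentrated in degrees
divisible by $2(p-1)$. Such a $Y$ is complex orientable, with $v_1$ a
unit.

To a sparse $Y$ we attach a \emph{triple} $(\pi_0Y,\psi,I)$. Here $\psi$
is the lift of Frobenius given by the $K(1)$-local power operation, and
$I$ is the $\Pi$-torsor over $\pi_0Y/p$ of trivializations of the formal
group, the Igusa tower. The completed $K$-homology $K_0^\vee Y$ is the
$p$-complete lift of $I$. Lifts of Frobenius extend uniquely along
\'etale maps, so the triple is equivalent to the $\psi$-$\theta$-algebra
$K_0^\vee Y$.

\begin{prop}[{\cite[Section 5]{LN1}, \cite[Proposition 3.3]{LN2}}]
\label{prop:k1}
Let $B$ be the $p$-completion of a finitely generated polynomial ring
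over $\mb Z_p$, with a lift of Frobenius $\psi$ and a $\Pi$-torsor $I$
over $B/p$. Then $(B,\psi,I)$ is the triple of a sparse $Y$. For every
sparse $Y'$, homotopy classes of maps $Y\to Y'$ correspond bijectively to
maps of triples.
\end{prop}

\begin{proof}
The associated $\psi$-$\theta$-algebra $V$ is the completion of an
ind-\'etale extension of its ring of invariants $B$, which is the
completion of a smooth algebra. By Galois descent, neither
$K_*\otimes V$ nor $K_*^\vee Y'$ has higher continuous
$\mb Z_p^\times$-cohomology. Under these hypotheses
\cite[Lemma 5.14]{LN1} says that the Goerss-Hopkins obstruction groups
$H^s(V,\Omega^t(-))$, with either coefficients, vanish if $s\ge2$ or $t$
is odd. Hence $V$ is realized by some $Y$, and maps to $Y'$ are classified
as stated. Finally $\pi_*Y=(K_*\otimes V)^{\mb Z_p^\times}$, so $Y$ is
sparse.
\end{proof}

\subsection{Chromatic gluing}\label{subsec:glue}

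\begin{prop}\label{prop:height3}
At $p=2$ there is a complete $\BPP{3}$.
\end{prop}

\begin{proof}
As $T$ is complex orientable, $L_{K(1)}T=T[x_1^{-1}]^\wedge_2$. By
Proposition~\ref{prop:T},
\[
B_3:=\pi_0L_{K(1)}T=\mb Z_2[x_2/x_1^3,\ x_3/x_1^7]^\wedge_2.
\]
The power operation and the formal group make $B_3$ into a triple. Let
$Y_3$ be the sparse spectrum realizing it. The $K(1)$-localizations of
$T_1$, $T_2$ and $T_{12}$ are sparse, and receive compatible maps of
triples from $B_3$. Proposition~\ref{prop:k1} provides maps from $Y_3$ to
the first two, and a homotopy between the composites to the third. So we
obtain a map $Y_3\to L_{K(1)}T$, which is an isomorphism on even homotopy
groups.

The homotopy of $Y_3\times_{L_{K(1)}T}T$ is then built from $M$ and from
the kernel and desuspended cokernel of $N\to N[x_1^{-1}]^\wedge_2$. By
Proposition~\ref{prop:T}, this map is injective, and is bijective above
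degree $-21$, as one checks modulo $2$. Therefore
\[
\widehat R_3=\tau_{\ge0}(Y_3\times_{L_{K(1)}T}T)
\]
has homotopy ring $M=\mb Z_2[v_1,v_2,v_3]$.
\end{proof}

The next statement is a variant of the criterion of \cite{LN1}, in which
the formal group over the polynomial ring need not be given in advance.
The prime is arbitrary.

\begin{prop}\label{prop:height2}
Let $E'$ be a $K(2)$-local $\Ei$-ring spectrum with
$\pi_*E'=\mb Z_p[v_1,v_2^{\pm1}]^\wedge_{(p,v_1)}$. Suppose that
$\pi_0E'=\mb Z_p[[t]]$ and that, with $z=1/t$, the subring
\[
B=\mb Z_p[z]^\wedge_p\ \subset\ \mb Z_p((t))^\wedge_p=\pi_0L_{K(1)}E'
\]
is stable under $\psi$. Then this inclusion is induced by a map
$Y_2\to L_{K(1)}E'$ with $Y_2$ sparse, and
$\widehat R_2=\tau_{\ge0}(Y_2\times_{L_{K(1)}E'}E')$ is a complete
$\BPP{2}$. There is a map from $\widehat R_2$ to a complete $\BPP{1}$.
\end{prop}

\begin{proof}
We have $\mb F_p((t))=\mb F_p[z]\oplus t\mb F_p[[t]]$, and
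$f\mapsto f^p-f$ is bijective on the second summand. So $\mb F_p[z]$ and
$\mb F_p((t))$ have the same \'etale cohomology with coefficients in any
finite abelian $p$-group. Restriction is therefore an equivalence on
$\Pi$-torsors (a case of the Katz-Gabber extension \cite{katz}). The
torsor of $L_{K(1)}E'$ thus extends to $B/p$, and
Proposition~\ref{prop:k1} gives $Y_2$ and the map.

In degree $2(p-1)m$, the Mayer-Vietoris map of the pullback reduces
modulo $p$ to $v_1^m$ times the difference map
\[
\mb F_p[z]\times t^{-\lfloor m/(p+1)\rfloor}\mb F_p[[t]]\to\mb F_p((t)).
\]
For $m\ge0$ this is surjective, and its kernel has basis $z^j$ for
$0\le j\le m/(p+1)$. The groups involved are $p$-complete and
torsion-free. Hence $\pi_*\widehat R_2$ is even, $p$-complete and
torsion-free, with reduction $\mb F_p[v_1,zv_1^{p+1}]$. Modulo $(p,v_1)$,
the class $zv_1^{p+1}$ is a nonzero multiple of $v_2$, as we see in $E'$.
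So $\widehat R_2$ is a complete $\BPP{2}$.

The series $\psi(z)\in z^p+pB$ defines a contraction of $p\mb Z_p$.
Evaluation at its fixed point $z_0$ is a map $B\to\mb Z_p$ commuting with
$\psi$. Give $\mb Z_p$ the induced torsor. Proposition~\ref{prop:k1}
gives a map $Y_2\to Y_1$ with $\pi_*Y_1=\mb Z_p[v_1^{\pm1}]$, and hence a
map $\widehat R_2\to\widehat R_1=\tau_{\ge0}Y_1$.
\end{proof}

\begin{prop}\label{prop:tower}
At $p=2$ there are maps $\widehat R_3\to\widehat R_2\to\widehat R_1$, with
$\widehat R_i$ a complete $\BPP{i}$.
\end{prop}

\begin{proof}
Let $\rho\co T\to E'$ be as in Section~\ref{subsec:k2}, and put
$t=\rho(x_1)^3/\rho(x_2)$. Then $\pi_0E'=\mb Z_2[[t]]$. Since
$\rho(x_3)=0$, the image of $B_3$ under $L_{K(1)}\rho$ is
$B=\mb Z_2[1/t]^\wedge_2$. This subring is therefore stable under $\psi$,
and Proposition~\ref{prop:height2} gives $Y_2$ and
$\widehat R_2\to\widehat R_1$.

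By the equivalence on torsors used in that proposition, the map of triples
induced by $Y_3\to L_{K(1)}T\to L_{K(1)}E'$ factors through the triple of
$Y_2$. Proposition~\ref{prop:k1} then supplies the left vertical map in
\[
\xymatrix{
Y_3\ar[r]\ar[d] & L_{K(1)}T\ar[d] & T\ar[l]\ar[d]^\rho\\
Y_2\ar[r] & L_{K(1)}E' & E',\ar[l]}
\]
together with a homotopy for the left square. Take pullbacks of the rows
and then connective covers.
\end{proof}

\subsection{The rational maps}

\begin{lem}\label{lem:rational}
Any sequence $\widehat R_n\to\cdots\to\widehat R_0$, with $\widehat R_i$ a
complete $\BPP{i}$, is the completion of a sequence as in
Theorem~\ref{thm:main}, iii).
\end{lem}

\begin{proof}
Orient all terms from $\widehat R_n$. Subtract from $v_i$ a polynomial in
$v_1,\ldots,v_{i-1}$ to obtain a class $x_i\in\pi_*\widehat R_n$ that maps
to zero in $\widehat R_{i-1}$. Let $F_i$ be the free rational $\Ei$-ring
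spectrum on $x_1,\ldots,x_i$. It maps to $\widehat R_i\otimes\mb Q$, and
to $F_{i-1}$ by killing $x_i$. By freeness the resulting squares commute
up to homotopy, and a linear diagram requires no further coherence. Put
\[
R_i=F_i\times_{\widehat R_i\otimes\mb Q}\widehat R_i.
\]
Since $\mb Q+\mb Z_p=\mb Q_p$ and $\mb Q\cap\mb Z_p=\mb Z_{(p)}$, we get
$\pi_*R_i=\mb Z_{(p)}[x_1,\ldots,x_i]$. So $R_i$ is complex orientable,
and comparison modulo $p$ with $\widehat R_i$ shows that it is a
generalized $\BPP{i}$.

The map $R_i\to R_{i-1}$ extends over the cofiber of $x_i$, and the
extension is an isomorphism on homotopy. By \cite[Theorem 4.4]{LN2},
$H^*R_i=\cA^*/\!/E(i)$. These modules are generated by their units, so the
induced maps are the projections.
\end{proof}

\section{The power operation computations}\label{sec:power}

Let $R$ be a complex oriented $p$-complete $\Ei$-ring spectrum with even,
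torsion-free homotopy. Let $a\in R^{2(p-1)}(B\Sigma_p)$ be the Euler class
of the reduced permutation representation. The quotient of
$R^{-*}(B\Sigma_p)$ by the transfer ideal is $R_*[[a]]/\tau(a)$. Here
$\tau$ is the series $[p](x)/x$ written in terms of $a$, so that
\[
\tau(a)=p+(\text{unit})\,v_1a+\cdots.
\]
The total power operation and the Thom isomorphism give a ring map
\[
P\co R_*\to R_*[[a]]/\tau(a).
\]
It multiplies degrees by $p$, and $P(r)\equiv r^p$ mod $a$. Applied to the
orientation class, it gives a homomorphism $f$ from the formal group law
of $R$ to the image of that law under $P$, with $f(x)\equiv x^p$ mod $a$
and $f'(0)=a$. See \cite{AHS} and \cite[Section 2]{LN1}.

\begin{lem}\label{lem:Pv}
For $n\ge2$ we have $P(v_{n-1})\equiv av_n$ mod
$(p,v_1,\ldots,v_{n-1},a^2)$.
\end{lem}

\begin{proof}
Work modulo this ideal, and let $[p]'$ be the $p$-series of the target of
$f$. It is a series in $x^p$, and $f(x)^p=x^{p^2}$. Hence
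\[
[p]'(x^p)=[p]'(f(x))=f([p](x))=av_nx^{p^n}+\cdots.
\]
It follows that $P(v_j)=0$ for $j<n-1$, and $P(v_{n-1})=av_n$.
\end{proof}

\subsection{An invariant coordinate at height $2$}

\begin{thm}\label{thm:coordinate}
Let $E'$ be a $K(2)$-local $\Ei$-ring spectrum with
$\pi_*E'=\mb Z_p[v_1,v_2^{\pm1}]^\wedge_{(p,v_1)}$. There is a $t$ with
$\pi_0E'=\mb Z_p[[t]]$ such that $z=1/t$ satisfies
$\psi(z)\in z^p\,\mb Z_p[[pz]]$. In particular $\mb Z_p[z]^\wedge_p$ is
stable under $\psi$.
\end{thm}

\begin{proof}
Let $t_0=v_1^{p+1}/v_2$, so that $\pi_0E'=\mb Z_p[[t_0]]$. By a
\emph{coordinate} we mean a unit multiple $t$ of $t_0$ in this ring. For a
coordinate $t$, put $q=p/t$. The subring
\[
\cR=\mb Z_p[[t,q]]/(tq-p)\ \subset\ \mb Z_p((t))^\wedge_p
\]
does not depend on $t$. It is a complete regular local ring with maximal
ideal $\mf m=(t,q)$. We first show that, for $r\in\pi_0E'$ and $t=t_0$,
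\begin{equation}\label{eq:shape}
\psi(r)\in r^p+p\cR,\qquad
\psi(t)=t^p(1+qU_t)\ \text{ with }U_t\in\cR^\times.
\end{equation}

The operation $\psi$ is obtained from $P$ by substituting for $a$ the
unique root of $\tau$ that is divisible by $p$ in $\pi_*L_{K(1)}E'$
\cite[Section 2.4]{LN1}. Note that
\begin{equation}\label{eq:poles}
v_1^{-j}\,\pi_{2(p-1)j}E'=t^{-\lfloor j/(p+1)\rfloor}\mb Z_p[[t]].
\end{equation}
Write the root as $a=p\beta/v_1$. By (\ref{eq:poles}), the equation
$\tau(a)/p=0$ has the form $1+c_1\beta+c_2\beta^2+\cdots=0$, where
$c_1\in\cR^\times$ and the later $c_j$ lie in $\mf m$ and tend to zero.
Hensel's lemma gives $\beta\in\cR^\times$.

By (\ref{eq:poles}) again, any series of degree zero in $a$ without
constant term evaluates into $p\cR\subset q\mf m$. This gives the first
part of (\ref{eq:shape}), and shows that $P(v_2)/v_2^p$ evaluates into
$1+q\mf m$. The term in $a^j$ of $P(v_1)/v_1^p$ evaluates into
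$p^jt^{-\lfloor(p+j)/(p+1)\rfloor}\cR$. For $j\ge2$ this lies in $q\mf m$.
For $j=1$ the term is $q$ times a unit, by Lemma~\ref{lem:Pv}. As
$t_0=v_1^{p+1}/v_2$, the second part of (\ref{eq:shape}) follows. In
particular $\psi\co\pi_0E'\to\cR$ is a local homomorphism, hence
continuous.

Let $\Lambda_t=\mb Z_p[[q]]+\mb Z_pt$, a closed subgroup of $\cR$. We seek
a coordinate with $U_t\in\Lambda_t$. Suppose that $t$ satisfies
(\ref{eq:shape}) with $U_t\in\Lambda_t+\mf m^N$ for some $N\ge2$. This
holds for $t_0$ and $N=2$, because $\cR=\Lambda_t+\mf m^2$.

The monomials $t^iq^j$ with $i+j=N$ span $\mf m^N/\mf m^{N+1}$, and those
with $i-j\le1$ lie in $\Lambda_t$. Since $U_t$ is a unit, there is an
integral combination $\epsilon$ of the remaining monomials
$t^iq^j=p^jt^{i-j}$ such that
\[
(1+\epsilon)U_t\in\Lambda_t+\mf m^{N+1}.
\]
Let $t'=t(1+\epsilon)$. Because $i-j\ge2$, we have
$\psi(\epsilon)\in\mf m^{N+2}$. The elements $p\epsilon$ and $\epsilon^p$
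also lie in $\mf m^{N+2}$. Therefore
\[
\frac{\psi(1+\epsilon)}{(1+\epsilon)^p}-1\ \in\ p\cR\cap\mf m^{N+2}
\ \subset\ q\,\mf m^{N+1}.
\]
Since $p/t'=q/(1+\epsilon)$, it follows that $t'$ satisfies
(\ref{eq:shape}) with $U_{t'}\equiv(1+\epsilon)U_t$ mod $\mf m^{N+1}$. The
subgroups $\Lambda_t$ and $\Lambda_{t'}$ agree modulo $\mf m^{N+1}$. So
$U_{t'}\in\Lambda_{t'}+\mf m^{N+1}$.

These coordinates converge to a coordinate $t$ with $U_t\in\Lambda_t$. Then
$1+qU_t$ is a unit of $\mb Z_p[[q]]=\mb Z_p[[pz]]$, and
$\psi(z)=z^p(1+qU_t)^{-1}$.
\end{proof}

\subsection{The obstruction at height $3$}

Let $O=\mb F_p[[w]]$. For $g\in O[[y]]$, write $g^{(p)}$ for the series
obtained by raising the coefficients to the $p$th power. Thus
$g^{(p)}(y^p)=g(y)^p$. A prime denotes the derivative in $y$.

\begin{prop}\label{prop:equation}
Suppose that a complete $\BPP{3}$ exists at $p$. Then there are
$g,q,Q\in O[[y]]$ with the following properties.
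\begin{enumerate}[i)]
\item Modulo $w$, the series $g$ and $Q$ are nonzero constant multiples of
$y^p$.
\item $Q'=cq$ for some nonzero $c\in O$.
\item $(d/dy)^{p-1}g$ is a nonzero element of $O$.
\item $g(Q(y))=g^{(p)}(y)\,q(y)^{p-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be a complete $\BPP{3}$. Specializing $(v_1,v_2,v_3)$ to $(0,1,0)$
gives a formal group law $G_0$ of height $2$ over $\mb F_p$. Because of
the grading, $x\mapsto\zeta x$ is an automorphism of $G_0$ for each
$\zeta\in\mb F_{p^2}^\times$. These automorphisms and Frobenius generate
the endomorphism algebra. So the square of Frobenius is central, and equals
$\lambda p$ for some $\lambda\in\mb Z_p^\times$.

Let $E$ be the Lubin-Tate spectrum of $(\mb F_p,G_0)$, with
$E_0=\mb Z_p[[w]]$, and let $D=L_{K(2)}(E\wedge R)$. By Landweber exactness
of $E$, the ring $\pi_*D$ is even, and $(p,w)$ is a regular sequence in it.
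By Hensel's lemma there is a unit $u\in\pi_2D$ with $u^{p^2-1}=v_2$,
congruent modulo $(p,w)$ to the periodicity element of $E$. Put
$y=v_3u^{1-p^3}$.

The $\mb F_p[y]$-algebra $\pi_0D/(p,w)$ classifies strict isomorphisms
between $G_0$ and the law with $(v_1,v_2,v_3)=(0,1,y)$. It is ind-\'etale,
by Lazard's theorem. The identity of $G_0$ is an $\mb F_p$-point over
$y=0$, and the completion of $\pi_0D$ at this point is $E_0[[y]]$.

We recall the structure on $\pi_0$ of a $K(2)$-local commutative
$E$-algebra \cite{AHS,strickland,rezk}. To each deformation of $G_0$ is
attached the corresponding base change of $\pi_0D$. An isogeny
$\phi\co G\to G'$ of deformations, lifting a power of Frobenius, induces an
algebra map from the base change for $G'$ to that for $G$. These maps
respect composition and base change. In characteristic $p$, the Frobenius
isogeny induces the relative Frobenius. In particular these maps preserve
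our $\mb F_p$-point, and pass to the completions. So $\phi$ is represented
by a power series $P_\phi(y)$, and $P_{\phi'\phi}=P_{\phi'}\circ P_\phi$.

The universal $\phi$ of degree $p$ is defined over
$A_1=E^0(B\Sigma_p)/{\rm transfer}$. Up to a unit, its derivative at the
origin is the Euler class, and we denote it by $a$. The ring $A_1$ is free
over $E_0$ on $1,a,\ldots,a^p$. The quotient $A_1/a=E_0/p$ classifies
Frobenius, so
\[
P_\phi(y)=y^p+a\,\Theta(y),\qquad\Theta\in A_1[[y]].
\]

We compute $\Theta$ modulo the maximal ideal of $A_1$. In
$\mb F_p[v_2,v_3]$, the only monomial of degree $2(p^3-1)$ is $v_3$, and
the only one of degree $2(p^4-1)$ is $v_2^{p^2+1}$. Write $a_R$ for the
Euler class of $R$. By Lemma~\ref{lem:Pv}, modulo $(p,v_1,a_R^2)$ we have
\[
P(v_2)=v_2^p+a_Rv_3,\qquad P(v_3)=v_3^p+c_0\,a_Rv_2^{p^2+1}
\]
with $c_0\in\mb F_p$. Put $\bar a=a_Ru^{p-1}$. Taking a root in the first
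formula gives $P(u)=u^p(1-\bar ay)$, and then
\[
P(y)=(y^p+c_0\bar a)(1-\bar ay)=y^p+\bar a(c_0-y^{p+1}).
\]
Modulo $(p,w,a^2)$, the class $\bar a$ is a nonzero constant multiple of
$a$. So $\Theta'$ reduces to a nonzero constant multiple of $y^p$.

Define $\hat\phi$ by $\hat\phi\phi=\lambda p$. It also lifts Frobenius, and
its derivative $\hat a$ at the origin satisfies $a\hat a=\lambda p$. Then
$P_\phi'=a\,b_\phi$, where
\begin{equation}\label{eq:b}
b_\phi=\lambda^{-1}\hat a\,y^{p-1}+\Theta'.
\end{equation}
Define $b_\phi$ for every isogeny of degree $p$ by base change from this
universal case. The chain rule gives
\[
P_{\lambda p}'=\lambda p\cdot h,\qquad
h=b_{\hat\phi}(P_\phi(y))\,b_\phi(y).
\]
The series $P_{\lambda p}$ has coefficients in $E_0$, and $A_1/E_0$ is
torsion-free. Hence $h\in E_0[[y]]$. In other words, after any base change,
$h$ depends only on the source of $\phi$.

Now let $G$ be the universal deformation over $O=E_0/p$. Let
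$F\co G\to G^{(p)}$ be Frobenius and $V=\hat F$, so that $\hat V=F$. The
derivative of $V$ at the origin is a unit times $w$. Put $g=b_F$, $q=b_V$
and $Q=P_V$. Properties i), ii) and iii) follow from (\ref{eq:b}) and the
computation of $\Theta'$, since $(d/dy)^p=0$ in characteristic $p$.

Computing $h$ for $G$ by means of $F$ gives $q(y^p)g(y)$. By base change,
the series $h$ for $G^{(p)}$ is $q(y)^pg^{(p)}(y)$. Computing the latter
by means of $V$ gives $g(Q(y))q(y)$. Cancelling $q\neq0$ proves iv).
\end{proof}

\begin{thm}\label{thm:obstruction}
There is no complete $\BPP{3}$ at an odd prime.
\end{thm}

\begin{proof}
Take $g,q,Q$ as in Proposition~\ref{prop:equation}. Regard them as
functions on the open unit disc over a completed algebraic closure of
$\mb F_p((w))$. By Weierstrass preparation, $g$ has $p$ zeros counted with
multiplicity, and $Q$ is a self-map of degree $p$. Since $Q$ has integral
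coefficients, it does not increase distances.

Let $e$ and $\tilde e$ denote the orders of vanishing of $g$ and $g^{(p)}$,
so that $\tilde e(\alpha^p)=e(\alpha)$. By iii), $e\le p-1$ everywhere. At
a point $\beta$, let $r(\beta)$ be the ramification index of $Q$ and
$d(\beta)$ the order of vanishing of $Q'$. Then $d\ge r-1$, with equality
exactly when $r<p$. By ii) and iv),
\begin{equation}\label{eq:orders}
r(\beta)\,e(Q(\beta))=\tilde e(\beta)+(p-1)\,d(\beta).
\end{equation}

Let $\Omega$ be the finite set of $\alpha$ with $e(\alpha)\not\equiv0$ mod
$p-1$. Summing (\ref{eq:orders}) over a fiber of $Q$ gives
\[
e(\alpha)\equiv\sum_{Q(\beta)=\alpha}\tilde e(\beta)\pmod{p-1}.
\]
So every point of $\Omega$ has the form $Q(\alpha^p)$ with
$\alpha\in\Omega$. The diameter $\delta<1$ of $\Omega$ therefore satisfies
$\delta\le\delta^p$, and $\Omega$ has at most one element. The
multiplicities of $g$ are at most $p-1$ and add up to $p\geq 3$. It follows
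that $g$ has exactly two zeros: a simple one, and a zero $\alpha$ of
multiplicity $p-1>1$.

At $\beta=\alpha^p$, equation (\ref{eq:orders}) reads
$r\,e(Q(\beta))=(p-1)(d+1)\ge(p-1)r$. Hence $Q(\beta)=\alpha$ and $d=r-1$,
so $r(\beta)<p$. The fiber over $\alpha$ then contains a second point
$\beta'$, also with $r(\beta')<p$. At $\beta'$, equation (\ref{eq:orders})
gives $\tilde e(\beta')=p-1$. But $\beta$ is the only zero of $g^{(p)}$ of
this multiplicity, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}
Clearly iii) implies ii).

Assume ii), and let $R$ be such a spectrum. By Angeltveit and Lind
\cite{angeltveit-lind}, its cohomology determines its completion:
$R^\wedge_p\simeq\BPP{n}^\wedge_p$ as spectra. For $n\ge4$ this spectrum has
no $\Ei$-structure \cite[Theorem 1.1.2]{lawson},
\cite[Theorem 1.2]{senger}. So $n\le3$.

The Adams spectral sequence of $R$ has $E_2$-term
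${\rm Ext}_{E(n)}(\mb F_p,\mb F_p)$, a polynomial algebra on $n+1$ classes
in even stems. It collapses, and $R$ is complex orientable. An orientation
$BP\to R$ induces the restriction map on $E_2$-terms, which sends the
classes detecting $p,v_1,\ldots,v_n$ to these polynomial generators. So
$R^\wedge_p$ is a complete $\BPP{n}$. By Theorem~\ref{thm:obstruction},
$n=3$ forces $p=2$. This proves i).

Assume i). Any complete $\BPP{1}$ maps to $H\mb Z_p$ by Postnikov
truncation. For $(n,p)=(3,2)$, statement iii) therefore follows from
Proposition~\ref{prop:tower} and Lemma~\ref{lem:rational}. It remains to
treat $n=2$, with $R_1=\ell$; smaller $n$ follow by omitting terms.

For $\lambda\in\mb Z_p^\times$, let $G_\lambda$ be the twist of the Honda
formal group of height $2$ over $\mb F_p$ by the unramified character with
value $\lambda$ on Frobenius. Let $E'_\lambda$ be the homotopy fixed points
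of the Lubin-Tate spectrum of $(\mb F_{p^2},G_\lambda)$ under
$\mb F_{p^2}^\times\rtimes{\rm Gal}(\mb F_{p^2}/\mb F_p)$
\cite{goerss-hopkins}. Its homotopy ring is
$\mb Z_p[v_1,v_2^{\pm1}]^\wedge_{(p,v_1)}$. Theorem~\ref{thm:coordinate} and
Proposition~\ref{prop:height2} give maps
$\widehat R_2\to\widehat R_1\to H\mb Z_p$.

Twisting identifies the deformations of the various $G_\lambda$, compatibly
with quotients by finite subgroups. So $\pi_0E'_\lambda$ and $\psi$ do not
depend on $\lambda$, and we may use the same $t$ and $z_0$ for all
$\lambda$. The Igusa torsor, on the other hand, is twisted by the image of
$\lambda$ in $H^1(\mb F_p,\Pi)=\Pi$. Choose $\lambda$ so that the torsor at
$z_0$ is trivial. Then $Y_1$ has the same triple as the $p$-complete
periodic Adams summand, and Proposition~\ref{prop:k1} gives
$\widehat R_1\simeq\ell^\wedge_p$.

The standard orientation of $\ell$ has $v_2=0$. It lifts along any map of
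even ring spectra that is surjective on homotopy: lift the orientation
class, and then make it $p$-typical. Use such a lift to $\widehat R_2$ in
Lemma~\ref{lem:rational}. The pullback defining $R_1$ is then the arithmetic
square of $\ell$, so $R_1\simeq\ell$. Lifting the standard orientation once
more, along $R_2\to\ell$, proves the last assertion.
\end{proof}

\end{document}
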